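\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm{e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
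\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Absolute continuity of the density of states]
{Doubling estimates for eigenfunctions, and absolute continuity of the density of states for continuum Anderson--Bernoulli operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the density of states measure of an alloy-type Schr\"odinger operator on $\RR^d$, $d\geq2$, is absolutely continuous near the bottom of the spectrum and near the edges of those gaps that are open for all intermediate couplings. The single-site potential is compactly supported and the law of the coupling constants is only assumed to be bounded and non-degenerate, so Bernoulli variables are allowed. For these, only log-H\"older continuity of the integrated density of states was known.

The main ingredient is a probabilistic doubling estimate for the tails of eigenfunctions. It shows that on every energy scale an eigenvalue is shifted by many almost independent parts of the potential.
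\end{abstract}
\maketitle

\section{Introduction}

The Schr\"odinger operator with a Bernoulli alloy-type potential is the simplest model for an electron in a binary alloy. One of its basic characteristics is the density of states measure $\nu$, which counts energy levels per unit volume. Whether this measure has a density is a natural question.

If the coupling constants have a bounded density, the answer is positive by Wegner's estimate \cite{Weg81}. More generally, $\nu$ inherits the modulus of continuity of the single-site law \cite{CHK07}. This gives no information when the law has atoms. In their proof of localization for the Bernoulli model, Bourgain and Kenig \cite{BK05} replaced the Wegner estimate by a much weaker bound, based on quantitative unique continuation and Sperner's lemma. Germinet and Klein \cite{GK13} extended this to all bounded non-degenerate laws and deduced that, near the bottom of the spectrum,
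\[
 \nu([E,E+\eps])\leq C|\log\eps|^{-p},\qquad p<3d/8 .
\]
For $d\leq3$, log-H\"older continuity with a smaller exponent holds at all energies and for all bounded potentials \cite{BK13}. These bounds do not even exclude that $\nu$ is carried by a set of Hausdorff dimension zero.

The answer cannot be positive for soft reasons. For the Bernoulli model on $\ZZ$ the measure $\nu$ is singular at large coupling \cite{CKM87,MM87}, while it has a density for certain small couplings \cite{Bou14}. In higher dimensions, Chulaevsky \cite{Chu16} obtained smoothness for single-site potentials of infinite range, where the potential at a point is already an infinite sum of independent variables.

In this paper we show that for $d\geq2$ and compactly supported single-site potentials, $\nu$ is absolutely continuous near spectral edges, at any strength of the disorder. The reason is that a localized eigenfunction has size $\e^{-t/2}$ along a large surface, and each site on this surface moves the eigenvalue by about $\e^{-t}$. The eigenvalue therefore resembles an infinite convolution, as in \cite{JW35}, with a growing number of terms on each scale.

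There are two obstacles. First, solutions of Schr\"odinger equations can decay superexponentially \cite{Mes92}. Deterministic unique continuation therefore allows the influences of neighbouring sites to differ by a huge factor, so that the scale $\e^{-t}$ could be skipped. We exclude this by a doubling estimate that holds with high probability. Second, eigenvalues could be degenerate. For this reason we work with the mean of a cluster of eigenvalues.

The use of unique continuation to bound the influence of a single site from below goes back to \cite{BK05}. Probabilistic unique continuation estimates, proved by revealing the potential step by step, were developed for lattice operators in \cite{DS20,LLZ26}. Our initial scale estimate follows \cite{ST20}.

Section~\ref{sec:main} contains the notation and the main result, and Section~\ref{sec:ucp} the deterministic estimates. We study clusters of eigenvalues in Section~\ref{sec:clusters} and prove the doubling estimate in Section~\ref{sec:doubling}. The main result is proved in Section~\ref{sec:proof}. We also need a multiscale analysis with better probabilities than those of \cite{BK05,GK13}, which is carried out in Appendix~\ref{sec:appendix}.

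\section{Notation and the main result}\label{sec:main}

Let $d\geq2$. We write $B(x,r)$ for open balls, $A(x;r,r')=\{r<|\cdot-x|<r'\}$ for annuli, and $\Lambda(x)$ for the unit cube centred at $x$. The centre is omitted if it is $0$. Points of $\ZZ^d$ are called sites, and $\norm{u}_\Omega$ is the norm of $L^2(\Omega)$. We consider
\[
 H_\omega=-\Delta+V_{\mathrm{per}}+\sum_{j\in\ZZ^d}\omega_jW_j,\qquad W_j=W(\cdot-j),
\]
on $L^2(\RR^d)$. Here $V_{\mathrm{per}}$ is real, bounded and $\ZZ^d$-periodic, and $W$ is measurable with
\[
 C_-\indic_{B(\delta_-)}\leq W\leq C_+\indic_{B(\delta_+)}
\]
for some $C_\pm>0$, $\delta_-\in(0,1/2)$ and $\delta_+\geq1$. The $\omega_j$ are independent with common law $\mu$, where $\{0,1\}\subset\supp\mu\subset[0,1]$. Every bounded law that is not a point mass can be brought to this form by changing $V_{\mathrm{per}}$ and $W$. Note that
\begin{equation}\label{eq:q}
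 q:=\sup_{a\in\RR}\mu([a-1/4,a+1/4])<1 .
\end{equation}
The density of states measure is $\nu(Z)=\EE\Tr\bigl[\indic_{\Lambda(0)}\indic_Z(H_\omega)\indic_{\Lambda(0)}\bigr]$.

Let $\Sigma$ be the union of the spectra of the periodic operators with $\omega_j\equiv s$, $s\in[0,1]$. We call $E_*\in\RR$ an \emph{edge} if it is an endpoint of a connected component of $\RR\setminus\Sigma$. The bottom of the almost sure spectrum is always an edge.

\begin{theorem}\label{thm:main}
Every edge $E_*$ lies in an open interval $I$ on which $\nu$ is absolutely continuous. More precisely, the spectrum of $H_\omega$ in $I$ is almost surely pure point, and for every Lebesgue null set $Z\subset I$ there is almost surely no eigenvalue in $Z$.
\end{theorem}

\begin{remark}
No covering condition on $W$ is needed. We do not prove that the density is bounded, and we make no claim about energies away from the edges.
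\end{remark}

From now on $E_*$ is fixed. Constants $c,C>0$ may depend on the model and on $E_*$, and from Section~\ref{sec:clusters} on also on a multiplicity $m$. Functions are real and may take values in row vectors of length $m$. For a symmetric $m\times m$ matrix $M$ we write $(H-M)u=Hu-uM$. Commutators of $H$ with cutoff functions are always estimated by Caccioppoli's inequality. Sets of configurations defined by the existence of certain functions are analytic, hence measurable for the completed measure.

For $n\in\mathbb N$ let $H_\omega^{n,x}$ be the operator on the torus $\RR^d/n\ZZ^d$ built from the $\omega_j$ with $j\in x+[-n/2,n/2)^d$.

\begin{definition}
Let $\ell_0$ be a large constant. A site $x$ is called
\begin{enumerate}[(i)]
\item \emph{$(E,L)$-good} if all $u$ with $u,\Delta u\in L^2(B(x,L))$ satisfy
\[
 \norm{u}_{\Lambda(x)}\leq \e^{L^2}\norm{(H_\omega-E)u}_{B(x,L)}+L^{-d}\norm{u}_{B(x,L)};
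\]
\item \emph{$L$-gapped} if there is an integer $n\in[7L,8L]$ such that, for every value of $\omega_x$ in $[0,1]$, we have $\dist(E_*,\sigma(H^{n,x}_\omega))\geq2L^{-1/4}$;
\item \emph{$(E,\rho)$-calm} if it is $\ell_0$-gapped and every site $z$ with $\ell_0\leq|z-x|\leq\rho$ is $(E,|z-x|^{1/2})$-good.
\end{enumerate}
\end{definition}

Goodness depends only on the $\omega_j$ with $|j-x|\leq L+\delta_+$. For large $\rho$, calmness depends only on those with $0<|j-x|\leq2\rho$.

Let $L$ be large and $\norm{M-E}\leq\e^{-L^3}$. At a good site the inequality in (i) remains true with $M$ in place of $E$ and $2L^{-d}$ in place of $L^{-d}$. In particular,
\begin{equation}\label{eq:step}
 \norm{u}_{\Lambda(x)}\leq\e^{L^2}\norm{(H_\omega-M)u}_{B(x,L)}+\tfrac14\max_{|z-x|\leq2L}\norm{u}_{\Lambda(z)} .
\end{equation}
Let $\Omega_k$ be the $2kL$-neighbourhood of a set $\Omega=\Omega_0$, and suppose that all sites whose cubes meet $\Omega_{k-1}$ are good. Summing squares and iterating gives
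\begin{equation}\label{eq:decay}
 \norm{u}_{\Omega}\leq\e^{2L^2}\norm{(H_\omega-M)u}_{\Omega_k}+4^{-k}\norm{u}_{\Omega_k}.
\end{equation}

The following theorem is proved in Appendix~\ref{sec:appendix}, using only Section~\ref{sec:ucp}. It provides the interval in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:msa}
There is $\zeta\in(0,1)$ with the following property. For every sufficiently large $\ell_0$ there are $L_1$ and an open interval $I$, centred at $E_*$ and of length at most $\ell_0^{-1/4}$, such that for all $E\in I$, $L\geq L_1$ and $\rho>0$
\[
 \PP(0\text{ is not $(E,L)$-good})\leq\e^{-L^\zeta},\qquad \PP(0\text{ is $(E,\rho)$-calm})\geq1/2 .
\]
\end{theorem}

\section{Unique continuation and single-site variations}\label{sec:ucp}

We begin with two forms of propagation of smallness. Crude constants suffice.

\begin{lemma}\label{lem:three}
Let $K>0$. The following holds with constants depending on $K$.
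\begin{enumerate}[(a)]
\item Let $\delta_-\leq r_1<r_2\leq r_3-1$ and $|\Delta u|\leq K|u|+|f|$ on $B(r_3)$. Then
\[
 \norm{u}_{B(r_2)}\leq\e^{Cr_3^3}\bigl(\norm{u}_{B(r_1)}+\norm f\bigr)^\theta\bigl(\norm{u}_{B(r_3)}+\norm f\bigr)^{1-\theta},
\]
where $\theta=\log\frac{r_3-\delta}{r_2}\big/\log\frac{r_3-\delta}{r_1-\delta}$ and $\delta=\delta_-/2$.
\item Let $w$ be large, and let $|\Delta u|\leq K|u|+|f|$ and $\norm u\leq1$ on $A(\delta_+,4w)$. If $\norm{u}_{B(z,w/4)}+\norm f\leq\eps\leq1$ for some $z$ with $|z|=2w$, then
\[
 \norm{u}_{A(\delta_++2,\delta_++3)}\leq\e^{Cw^3}\eps^{c/\log w}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classical Carleman estimate with power weights, cf.~\cite{ABG81}. If $\phi\in H^2$ is supported in $A(r,r')$ and $\alpha\in\RR$, then
\begin{equation}\label{eq:carleman}
 |\alpha+1|\,\norm{|x|^\alpha\phi}\leq\log(r'/r)\,\norm{|x|^{\alpha+2}\Delta\phi}.
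\end{equation}
To see this, put $s=\log|x|$, $v=|x|^{\alpha+d/2}\phi$ and $T=(-\Delta_{S^{d-1}}+(d-2)^2/4)^{1/2}$. Then
\[
 |x|^{\alpha+2+d/2}\Delta\phi=(\partial_s-\alpha-1-T)(\partial_s-\alpha-1+T)v .
\]
On the cylinder, $\norm{(\partial_s-S)v}^2=\norm{\partial_sv}^2+\norm{Sv}^2$ for $S=\alpha+1\pm T$. One factor is thus bounded below by $|\alpha+1|$. The other is bounded below by $1/\log(r'/r)$, by Poincar\'e's inequality. This proves \eqref{eq:carleman}. For $|\alpha|\geq\beta_0:=Cr'^2\log(2r'/r)$ the term $K|u|$ can be absorbed.

(a) Cut $u$ off in $A(r_1-\delta,r_1)$ and in $A(r_3-\delta,r_3)$, and take $\alpha=-\beta\leq-\beta_0$. Denoting the two brackets in the claim by $X\leq Y$, we obtain
\[
 \norm u_{B(r_2)}\leq C\Bigl(\frac{r_2}{r_1-\delta}\Bigr)^\beta X+C\Bigl(\frac{r_2}{r_3-\delta}\Bigr)^\beta Y .
\]
Now choose $\beta=\beta_0+\log(Y/X)/\log\frac{r_3-\delta}{r_1-\delta}$.

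(b) Apply (a) a bounded number of times, with radii $w/4,w/2,w$ and centres on the sphere of radius $2w$. This gives $\norm u_{A(2w-1,2w)}\leq\e^{Cw^3}\eps^c$. Cut $u$ off in this annulus and in $A(\delta_+,\delta_++1)$, and take $\alpha=\beta\geq\beta_0$. Then
\[
 \norm{u}_{A(\delta_++2,\delta_++3)}\leq C\Bigl(\frac{\delta_++1}{\delta_++2}\Bigr)^\beta+(2w)^\beta\e^{Cw^3}\eps^c .
\]
Now choose $\beta=\beta_0+c\log(1/\eps)/(2\log 2w)$.
\end{proof}

The next lemma shows that at a calm site the effect of changing the coupling constant cannot cancel.

\begin{lemma}\label{lem:calm}
Let $\ell_0$ be sufficiently large, and let $\rho$ be sufficiently large depending on $\ell_0$. Suppose that $|E-E_*|\leq\ell_0^{-1/4}/2$, that $\norm{M-E}\leq\e^{-\rho^2}$, that $y$ is $(E,\rho)$-calm, and that $\omega_y+b\in[0,1]$. Let $u$ and $u'=u+s$ satisfy
\[
 (H_\omega-M)s=-bW_yu'+f\quad\text{on }B(y,2\rho),
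\]
and put $a=\norm{W_y^{1/2}u}$. If $\norm s\leq\exp(\rho^{9/20})a$ and $\norm f\leq\e^{-2\rho}a$ on this ball, then
\[
 ca^2\leq\langle u,W_yu'\rangle\leq Ca^2,
\]
with constants depending on $\ell_0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ on $B(y,2\ell_0+1)$ and supported in $B(y,3\ell_0-1)$. Start from a cube that meets $A(y;2\ell_0,3\ell_0)$ and iterate \eqref{eq:step} for $s$, with $L=|z-y|^{1/2}$, as long as the current site $z$ satisfies $\ell_0\leq|z-y|\leq\rho$. Each step changes $|z-y|^{1/2}$ by at most $2$. Hence, with $\eps=\e^{-\sqrt{\ell_0}/6}$,
\begin{align*}
 \norm s_{A(y;2\ell_0,3\ell_0)}&\leq C\ell_0^{d}\bigl(\e^\rho\norm f+4^{-\sqrt{\ell_0}/6}\norm{\chi s}+4^{-\sqrt\rho/3}\norm s_{B(y,2\rho)}\bigr)\\
 &\leq\eps(\norm{\chi s}+a).
\end{align*}
Let $G_b=(H_\omega^{n,y}+bW_y-M)^{-1}$ on the torus provided by the gap condition. Then $\norm{G_{b'}}\leq\ell_0$ for all $b'$ between $0$ and $b$. We apply $G_0$ to the equation for $\chi s$ and find
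\[
 \norm{\chi s+bG_0W_yu'}\leq C\ell_0\eps(\norm{\chi s}+a).
\]
With $a'=\norm{W_y^{1/2}u'}$ this gives $\norm{\chi s}\leq C\ell_0(a+a')$, and then
\[
 W_y^{1/2}u=T_bW_y^{1/2}u'+O\bigl(\ell_0^2\eps(a+a')\bigr),\qquad T_b=1+bW_y^{1/2}G_0W_y^{1/2}.
\]
The selfadjoint operator $T_{b'}$ has the inverse $1-b'W_y^{1/2}G_{b'}W_y^{1/2}$ for all $b'$ between $0$ and $b$, and $T_0=1$. By continuity, $c/\ell_0\leq T_b\leq C\ell_0$. Since $\eps$ is smaller than any fixed power of $1/\ell_0$, the numbers $a$ and $a'$ are comparable and the claim follows.
\end{proof}

\section{Clusters of eigenvalues}\label{sec:clusters}

We fix $\ell_0$ and $I$ as in Theorem~\ref{thm:msa} and Lemma~\ref{lem:calm}, and put $\ell(r)=(\log r)^{2/\zeta}$. Throughout, $t$ is a large integer, and
\[
 r_t=t^{1/8},\qquad \ell=\ell(t),\qquad\gamma=\e^{-\ell^3}.
\]
A quantity is \emph{negligible} if it is $O(t^{-p})$ for every $p$.

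\subsection{Selecting a cluster}
Fix an orthogonal projection $Q$ of finite rank $m\geq1$ in $L^2(\RR^d)$. A rational $E\in I$ is a \emph{seed} if there is an $m$-dimensional space of $H^2$-functions supported in $B(r_t)$ whose projection $\Pi$ satisfies
\[
 \norm{\Pi-Q}\leq1/8,\qquad\norm{(H_\omega-E)\Pi}\leq\exp(-t^{1/10}).
\]
Let $E_t$ be the first seed in a fixed enumeration of the rationals. Let $\cA_t$ be the event that a seed exists and that there is no $(m+1)$-dimensional space of $H^2$-functions $\phi$ supported in $B(4r_t)$ with $\norm{(H_\omega-E_t)\phi}\leq\e^{-3\ell^2}\norm\phi$. This event depends only on the $\omega_j$ with $|j|\leq5r_t$.

The first step in the next proof, from a fixed energy to all energies, is a known device, cf.~\cite{ETV11}.

\begin{proposition}\label{prop:loc}
Almost surely, the spectrum of $H_\omega$ in $I$ is pure point and every eigenvalue $\lambda\in I$ has an eigenprojection $P_\lambda$ of finite rank. Moreover, if $\norm{P_\lambda-Q}\leq1/10$, then $\omega\in\cA_t$ for all large $t$.
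\end{proposition}

\begin{proof}
Let $\eps_n=\exp(-n^{\zeta/2}/8)$ and let $H_n$ be the Dirichlet restriction of $H_\omega$ to $B(n)$. By Theorem~\ref{thm:msa} and the Borel--Cantelli lemma, the following holds almost surely for large $n$.
\begin{enumerate}[(i)]
\item For all $E\in I$ outside a set of measure at most $\eps_n^4$, all sites in $B(n)$ are $(E,\sqrt n)$-good.
\item All sites with $2n\leq|y|<2n+2$ are $(E,\ell(|y|))$-good for all $E\in\sigma(H_n)\cap I$.
\end{enumerate}
For (i) we use Fubini's theorem and Markov's inequality. For (ii) we use that there are at most $Cn^d$ such energies and that they are independent of the potential near $y$.

Let $u\neq0$ be a polynomially bounded solution of $H_\omega u=\lambda u$ with $\lambda\in I$. Suppose that $\dist(\lambda,\sigma(H_n))\geq2\eps_n$, and choose $E$ as in (i) with $|E-\lambda|\leq\eps_n^4$. By \eqref{eq:decay} at the energy $E$ and the resolvent identity,
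\[
 \norm{\indic_{B(n/4)}(H_n-\lambda)^{-1}\indic_{A(n-1,n)}}\leq2\eps_n^2 .
\]
Hence $\norm u_{B(n/4)}\leq C\eps_n^2\norm u_{B(n)}$, which is false for large $n$. So $\lambda$ is within $2\eps_n$ of $\sigma(H_n)$ for all large $n$. By (ii) we may now iterate \eqref{eq:step} with $M=\lambda$. For large $|y|$ and all $\phi\in H^2_{\mathrm{loc}}$ we obtain
\begin{equation}\label{eq:tails}
 \norm\phi_{\Lambda(y)}\leq2\e^{\ell(2|y|)^2}\norm{(H_\omega-\lambda)\phi}_{B(3|y|)}+\exp(-|y|^{9/10})\norm\phi_{B(3|y|)}.
\end{equation}
Thus $u\in L^2$, and the spectrum in $I$ is pure point by the expansion in generalized eigenfunctions \cite{Sim82}. By \eqref{eq:tails}, the unit ball of each eigenspace is compact.

Let $\norm{P_\lambda-Q}\leq1/10$. Cutting off the eigenfunctions shows that a seed exists for large $t$, and every seed is within $C\exp(-t^{1/10})$ of $\lambda$. If $\cA_t$ failed infinitely often, there would be unit vectors $\phi_t$, supported in $B(4r_t)$, with $P_\lambda\phi_t=0$ and $\norm{(H_\omega-\lambda)\phi_t}\leq2\e^{-3\ell^2}$. They are bounded in $H^2$ and have uniformly small tails by \eqref{eq:tails}. A subsequence then converges to an eigenfunction for $\lambda$ that is orthogonal to the eigenspace, a contradiction.
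\end{proof}

From now on $H$ denotes the torus operator $H_\omega^{2t^2,0}$, and $E=E_t$. Let $\cG_t$ be the event that $\cA_t$ holds and all sites of the torus with $|z|\geq2r_t$ are $(E,\ell)$-good. Since $E_t$ is independent of the potential near these sites, $\PP(\cA_t\setminus\cG_t)$ is negligible.

\begin{lemma}\label{lem:cluster}
On $\cG_t$ the operator $H$ has exactly $m$ eigenvalues in $[E-2\gamma,E+2\gamma]$, and they are within $\exp(-t^{1/10})$ of $E$. Let $U$ be a row of corresponding orthonormal eigenfunctions, write $HU=UM$, and put $\lambda_t=\Tr M/m$. Then
\begin{equation}\label{eq:Udecay}
 \norm U_{\{|x|\geq R\}}\leq\e^{-R/(2\ell)}\qquad\text{for }R\geq t^{1/4}/2 .
\end{equation}
On $\cG_t\cap\cG_{t+1}$ we have $|\lambda_{t+1}-\lambda_t|\leq\e^{-2t}$. If $\omega\in\cG_t$ and $H_\omega$ has an eigenvalue $\lambda$ with $\norm{P_\lambda-Q}\leq1/10$, then $|\lambda-\lambda_t|\leq\e^{-2t}$.
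\end{lemma}

\begin{proof}
The seed gives $m$ eigenvalues within $\exp(-t^{1/10})$ of $E$. By \eqref{eq:decay}, a unit vector in the spectral subspace of $[E-2\gamma,E+2\gamma]$ has norm at most $\e^{-4\ell^2}$ outside $B(3r_t)$. If this subspace had dimension greater than $m$, a cutoff would contradict $\cA_t$. Estimate \eqref{eq:Udecay} also follows from \eqref{eq:decay}.

The projection onto this subspace differs from $\Pi$ by $o(1)$. Cutting $U$ off at radius $t^{3/2}$, we get $V$ on $\RR^d$ with $\norm{H_\omega V-VM}\leq\e^{-3t}$. Let $V',M'$ be the same objects for $t+1$, or else an orthonormal eigenbasis for $\lambda$ and $M'=\lambda$. The projections onto the spans of $V$ and $V'$ are within $1/7$ of $Q$, so $N=V'^*V$ satisfies $\norm{N^{-1}}\leq2$. Since $M'N-NM=O(\e^{-3t})$, the traces of $M$ and $M'$ differ by $O(\e^{-3t})$.
\end{proof}

\subsection{Comparing two configurations}
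Let $\omega,\omega'\in\cG_t$ agree for $|j|\leq5r_t$. We mark the objects belonging to $\omega'$ with a prime, and put
\[
 D=H'-H,\qquad P'=U'U'^*,\qquad\tilde U=P'U,\qquad s=\tilde U-U .
\]
From $(H'-M)U=DU$ and Lemma~\ref{lem:cluster} we get
\begin{gather}
 (H'-M)s=-(1-P')DU,\qquad(H-M)s=-D\tilde U+P'DU,\label{eq:s}\\
 \norm s\leq\gamma^{-1}\norm{DU},\qquad\norm{P'DU}\leq\norm{U'}_{\supp D}\norm{DU}.\label{eq:sbound}
\end{gather}
In all applications $\norm s$ will be negligible. The matrix $N=U'^*U$ satisfies $\tilde U=U'N$, $N^*N=1-s^*s$ and $M'N-NM=U'^*DU$. Therefore
\begin{gather}
 (1-\norm s^2)|U'|^2\leq|\tilde U|^2\leq|U'|^2\quad\text{pointwise},\label{eq:moduli}\\
 m(\lambda_t'-\lambda_t)=\Tr\bigl[(1-s^*s)^{-1}\tilde U^*DU\bigr].\label{eq:trace}
\end{gather}

We also need a local improvement of \eqref{eq:sbound}. Let $R_1$ be the largest power of $2$ below $(\log t)^{1/200}$, let $R_2$ be the smallest power of $2$ above $\ell^{40}$, and let $\ell_1=R_1^{1/30}$. A site $x$ is \emph{regular} if all sites within distance $R_2^2$ of $x$ are $(E,\ell_1)$-good. We claim that
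\begin{equation}\label{eq:local}
 \norm s_{B(x,10R)}\leq\exp(R^{1/10})\norm{DU}
\end{equation}
if $R\geq R_2$, and also if $R_1\leq R<R_2$ and $x$ is regular for $\omega'$. The first case is contained in \eqref{eq:sbound}. In the second case, combine \eqref{eq:s} and \eqref{eq:sbound} with \eqref{eq:decay} for $L=\ell_1$ and $k=\lfloor R_2^2/(4\ell_1)\rfloor$.

\section{Doubling estimates}\label{sec:doubling}

On $\cG_t$ put $g_x(r)=\log\norm U_{B(x,r)}$ and $h(x)=g_x(\sqrt d)$. Lemma~\ref{lem:three}(a) with $r_3=t^{1/5}$ gives
\begin{equation}\label{eq:apriori}
 g_x(20t^{1/100})\leq\tfrac9{10}h(x)+t^{2/3}.
\end{equation}
Let $x$ be a site with $|x|\geq t^{1/4}/2$, and let $R_1\leq R\leq(2t)^{1/100}$. We denote by $\cS(x,R)$ the event that $\cG_t$ holds, that $x$ is regular in case $R<R_2$, and that
\[
 g_x(10R)\leq-t/4,\qquad g_x(2R)-g_x(R)>R^{100},\qquad g_x(4R)-g_x(2R)\leq(2R)^{100}.
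\]
On this event $U$ decays steeply towards $x$. This is unlikely, because the wave scattered by a single site decays much more slowly.

\begin{proposition}\label{prop:steep}
For any values of the $\omega_j$ with $|j-x|\geq3R$, the conditional probability of $\cS(x,R)$ is at most $\exp(-c\sqrt R)$.
\end{proposition}

\begin{proof}
Write $\cS=\cS(x,R)$, $g=g_x$, $\tau=R^{99}$, $w=R^{1/2}$ and $\rho=R^{1/4}$. We apply Lemma~\ref{lem:three}(a) with the radii $(R,r,r+p)$ and $(r,r+p,4R)$. On $\cS$ this yields
\begin{equation}\label{eq:slope}
 c\tau p\leq g(r+p)-g(r)\leq C\tau p\qquad\text{if } r\geq2R,\ p\geq1,\ r+p\leq7R/2 .
\end{equation}
For integers $0\leq k\leq w$ let $\varrho_k=3R-kw$ and $J_k=\{j:B(j,\delta_+)\subset B(x,\varrho_k)\}$. Let $\pi_k$ be the probability of $\cS$ given the $\omega_j$ with $j\notin J_k$. It suffices to prove
\begin{equation}\label{eq:contract}
 \sup\pi_k\leq\tfrac12(1+q)\sup\pi_{k+1}\qquad\text{for }k+1\leq w.
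\end{equation}
Fix the variables outside $J_k$. All configurations below have these values. We may assume that one of them, say $\omega^\circ$, belongs to $\cS$. Let $g_0$ be its value of $g(\varrho_k+2)$.

\emph{Step 1: Choice of a site.}
By \eqref{eq:slope} there is a cube $\Lambda(z)$ meeting $A(x;\varrho_k,\varrho_k+2)$ on which $U^\circ$ has norm at least $R^{-d}\e^{g_0}$. Compare $\omega^\circ$ with any $\omega\in\cS$. The difference of the potentials is supported in $B(x,\varrho_k)$, where $U^\circ$ has norm at most $\e^{g_0-c\tau}$. By \eqref{eq:local} and \eqref{eq:moduli}, every $\omega\in\cS$ therefore satisfies
\[
 |g(\varrho_k+2)-g_0|\leq1,\qquad\norm U_{\Lambda(z)}\geq\tfrac12R^{-d}\e^{g_0}.
\]
Choose a site $y$ with $|y-z|\leq4\rho$ and $B(y,3\rho)\subset A(x;\varrho_{k+1},\varrho_k)$. We apply Lemma~\ref{lem:three}(a) around $y$ with the radii $\delta_-,5\rho,10\rho$ and use \eqref{eq:slope}. For every $\omega\in\cS$ this gives
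\begin{equation}\label{eq:alower}
 a:=\norm{W_y^{1/2}U}\geq\exp(g_0-C\tau\rho\log R).
\end{equation}

\emph{Step 2: If $y$ is calm, then $\omega_y$ is almost determined.}
Let $\omega,\omega'\in\cS$ agree outside $J_{k+1}\cup\{y\}$, and let $y$ be $(E,\rho)$-calm. Suppose that $b=\omega_y'-\omega_y$ satisfies $|b|\geq1/4$. By \eqref{eq:slope}, both $U$ and $U'$ have norm at most $\e^{g_0-c\tau w}$ on $B(x,\varrho_{k+1})$. Moreover $\norm{P'DU}\leq C\e^{g_0-t/4}$ by \eqref{eq:sbound}, and $\tau w=o(t)$. Hence \eqref{eq:s} takes the form
\begin{equation}\label{eq:dark}
 (H-M)s=-bW_y\tilde U+f,\qquad\norm f+\norm s_{B(x,\varrho_{k+1})}\leq\e^{g_0-c\tau w}.
\end{equation}
By \eqref{eq:alower} we have $\norm{DU}\leq Ca$, so \eqref{eq:local} gives $\norm s_{B(x,10R)}\leq C\exp(R^{1/10})a$. Thus Lemma~\ref{lem:calm} applies, and $\langle U,W_y\tilde U\rangle\geq ca^2$.

Let $\Omega=A(y;\delta_++2,\delta_++3)$, and let $\chi$ pass from $1$ to $0$ in $\Omega$. Testing the equation in \eqref{eq:dark} with $\chi U$ gives
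\[
 ca^2\leq|\langle[\Delta,\chi]U,s\rangle|+|\langle\chi U,f\rangle|\leq C\e^{g_0}(\norm s_\Omega+\norm f).
\]
Hence $\norm s_\Omega\geq\exp(g_0-C\tau\rho\log R)$. On the other hand, $B(x,\varrho_{k+1})$ contains a ball of radius $w/4$ whose centre is at distance $2w$ from $y$. Lemma~\ref{lem:three}(b), applied to $\e^{-g_0-R}s$, yields
\[
 \norm s_\Omega\leq\exp(g_0+R+Cw^3-c\tau w/\log w).
\]
Since $w=\rho^2$, these bounds are incompatible for large $R$. So $|b|<1/4$.

\emph{Step 3: Conclusion.}
The site $y$ was chosen before any variable in $J_k$. Its calmness depends only on variables in $J_k\setminus(J_{k+1}\cup\{y\})$ and has probability at least $1/2$. Fix these variables such that $y$ is calm. By Step~2, the values of $\omega_y$ with $\pi_{k+1}>0$ form a set of diameter at most $1/4$. Now \eqref{eq:q} implies \eqref{eq:contract}.
\end{proof}

Let $\cG_t^+$ be the event that $\cG_t$ holds and no $\cS(x,R)$ with dyadic $R\geq R_2$ occurs. Then $\PP(\cA_t\setminus\cG_t^+)$ is negligible. We say that $U$ is \emph{$R$-flat at $x$} if
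\[
 |g_y(r)-h(x)|\leq R^{101}\qquad\text{whenever }|y-x|\leq R/4\text{ and }\delta_-\leq r\leq R/2 .
\]

\begin{corollary}\label{cor:flat}
Let $\omega\in\cG_t^+$, and let $x$ be a site with $|x|\geq t^{1/4}/2$ and $-t\leq h(x)\leq-t/3$. Then $U$ is $R_2$-flat at $x$. If in addition $x$ is regular and no $\cS(x,R)$ with dyadic $R\in[R_1,R_2)$ occurs, then $U$ is $R_1$-flat at $x$.
\end{corollary}

\begin{proof}
Let $i=2$ or $i=1$, respectively. Suppose that $g_x(2R)-g_x(R)>R^{100}$ for some dyadic $R\geq R_i$, and take the largest such $R$. Since $h(x)\geq-t$, we have $R^{100}\leq2t$. By \eqref{eq:apriori} the event $\cS(x,R)$ occurs, contrary to the assumption.

Hence $g_x(2R_i)-g_x(R_i)\leq R_i^{100}$, and Lemma~\ref{lem:three}(a) gives $g_x(2R_i)-g_x(\delta_-)\leq CR_i^{100}\log R_i$. A second application, around $y$ and with the radii $\delta_-,R_i/2,R_i$, gives $g_x(2R_i)-g_y(\delta_-)\leq CR_i^{100}\log^2R_i$. The claim follows by monotonicity.
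\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Put $\sigma=R_2^{202}$, $\rho_1=\sigma^2$ and $\rho_2=\sigma^4$. These numbers are bounded by powers of $\log t$, and $\e^{-\sigma}$ is negligible. Let $X$ be the set of sites with $t^{1/4}\leq|x|\leq2t^{3/2}$. The \emph{block} of $x\in X$ consists of the sites $j$ with $|j-x|\leq\rho_1$. On $\cG_t$ we put
\[
 B_x=B(x,\rho_1+\delta_+),\qquad a_x(\omega)=\norm U_{B_x}.
\]
By \eqref{eq:Udecay}, the norm of $U$ on $\bigcup_{x\in X}B_x$ is at most $\exp(-t^{1/5})$. If $\omega,\omega'\in\cG_t$ differ only on the block of $x$, then \eqref{eq:sbound}--\eqref{eq:trace} give
\begin{equation}\label{eq:oneblock}
 a_x(\omega')\leq C\gamma^{-1}a_x(\omega),\qquad|\lambda_t(\omega')-\lambda_t(\omega)|\leq C\gamma^{-1}a_x(\omega)^2 .
\end{equation}

\subsection{Blocks that act on the scale $\e^{-t}$}
We call $x\in X$ \emph{critical} if $-t/2+\sigma\leq\log a_x\leq-t/2+2\sigma$. The next lemma has no analogue for $d=1$.

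\begin{lemma}\label{lem:many}
On $\cG_t^+$ there are at least $t^{1/5}$ critical sites with mutual distances at least $3\rho_2$.
\end{lemma}

\begin{proof}
Consider the segments $\{(i,k,0,\dots,0):0\leq i\leq t^{3/2}\}$, where $k\in[t^{1/4},2t^{1/4}]$ is a multiple of $3\rho_2$. It suffices to find a critical site on each. At $i=0$, Lemma~\ref{lem:three}(a) with the radii $\delta_-,3t^{1/4},6t^{1/4}$ gives $\log a_x\geq-Ct^{3/4}\log t$. At the other end, $\log a_x\leq-t$ by \eqref{eq:Udecay}.

Let $x$ be the first site with $\log a_x\leq-t/2+2\sigma$. Since its predecessor violates this bound, there is a site $y$ at bounded distance from $B_x$ with $h(y)\geq-t/2+2\sigma-C\log\rho_1$. By \eqref{eq:apriori} at $x$, we have $h(y)\leq-t/3$. So $U$ is $R_2$-flat at $y$, and $\log a_x\geq h(y)-\sqrt\sigma\geq-t/2+\sigma$.
\end{proof}

For $\omega\in\cG_t$, let $\omega^x$ be obtained by resampling the block of $x$, and let $\PP_x,\EE_x$ refer to this resampling. We put $\Delta_x=\lambda_t(\omega^x)-\lambda_t(\omega)$ if $\omega^x\in\cG_t$, and $\Delta_x=0$ otherwise.

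\begin{lemma}\label{lem:phase}
Let $x$ be critical for $\omega\in\cG_t$, and let $\PP_x(\omega^x\notin\cG_t^+)\leq1/t$. Then
\[
 |\EE_x\e^{i\xi\Delta_x}|\leq1-t^{-1/20}\qquad\text{for }\e^t\leq|\xi|\leq6\e^t .
\]
\end{lemma}

\begin{proof}
Call a site $z$ \emph{interior} if $|z-x|\leq\rho_1-2R_2^2$. Each of the following properties of $\omega^x$ fails with $\PP_x$-probability at most $\exp(-(\log t)^c)$:
\begin{enumerate}[(i)]
\item all interior sites are regular;
\item no $\cS(z,R)$ with $z$ interior and dyadic $R\in[R_1,R_2)$ occurs;
\item every interior site has an $(E,\sqrt{R_1})$-calm site within distance $R_1/4$.
\end{enumerate}
This follows from Theorem~\ref{thm:msa}, Proposition~\ref{prop:steep} and a union bound. For (iii) we use $c\sqrt{R_1}$ independent trials.

Suppose that $\omega^x\in\cG_t^+$ has these properties, and let $U$ and $h$ refer to $\omega^x$. By \eqref{eq:oneblock}, $-t/2+\sigma/2\leq\log a_x(\omega^x)\leq-t/2+3\sigma$. So there is a site $y_0$ with $|y_0-x|\leq\rho_1+C$ and $h(y_0)\geq-t/2+\sigma/4$. On the other hand, \eqref{eq:decay} gives $h(x)\leq-t/2-\sigma$. By \eqref{eq:apriori}, $h\leq-t/3$ on $B(x,2\rho_1)$.

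Follow a shortest lattice path from $y_0$ to $x$ that stays at bounded distance from the straight segment. Let $z$ be the last site before $h$ first falls below $h_0:=-t/2-(\log t)^{3/4}$. By $R_2$-flatness, each step up to that moment changes $h$ by at most $\sqrt\sigma$. Hence $z$ is reached after at least $\sqrt\sigma/5$ steps, and all sites within distance $R_1$ of $z$ are interior. By Corollary~\ref{cor:flat}, $U$ is $R_1$-flat at $z$. In particular, $|h(z)-h_0|\leq R_1^{101}\leq(\log t)^{0.51}$. The calm site $y$ near $z$ provided by (iii) therefore satisfies
\begin{equation}\label{eq:level}
 \e^{-t}\exp\bigl(-3(\log t)^{3/4}\bigr)\leq\norm{W_y^{1/2}U}^2\leq\e^{-t}\exp\bigl(-(\log t)^{3/4}\bigr).
\end{equation}

Consequently there is a fixed interior site $y$ such that, with $\PP_x$-probability at least $c\rho_1^{-d}$, we have $\omega^x\in\cG_t$, the site $y$ is calm, and \eqref{eq:level} holds. Let $\omega'$ be obtained from $\omega^x$ by resampling the variable at $y$, and let $b$ be the change of this variable. Since $\omega'$ has the same law as $\omega^x$, with probability at least $c\rho_1^{-d}$ we have in addition that $|b|\geq1/4$, that $\omega'\in\cG_t$, and that $y$ is regular for $\omega'$.

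In this case \eqref{eq:s}, \eqref{eq:sbound} and \eqref{eq:local} with $R=R_1$ allow us to apply Lemma~\ref{lem:calm} with $\rho=\sqrt{R_1}$. By \eqref{eq:trace}, $|\lambda_t(\omega')-\lambda_t(\omega^x)|$ is then comparable to $\norm{W_y^{1/2}U}^2$. Denoting by $\Delta_x'$ the value of $\Delta_x$ for $\omega'$, we obtain $t^{-1/100}\leq|\xi(\Delta_x'-\Delta_x)|\leq1$. Finally, by Jensen's inequality in the variables other than $\omega_y$,
\[
 |\EE_x\e^{i\xi\Delta_x}|^2\leq\EE\cos\bigl(\xi(\Delta_x'-\Delta_x)\bigr)\leq1-c\rho_1^{-d}t^{-1/50}.\qedhere
\]
\end{proof}

\subsection{Resampling many blocks}
Distant blocks act almost additively. Put $\eta=\e^{-\rho_1}$.

\begin{lemma}\label{lem:add}
Let the sites of $Y\subset X$ have mutual distances at least $\rho_2$. Let $\omega^Y$ differ from $\omega$ only on their blocks, and let $\omega^x$, $x\in Y$, carry only the change on the block of $x$. Suppose that all these configurations belong to $\cG_t$, and put $a=\max_{x\in Y}a_x(\omega)$. Then
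\begin{equation}\label{eq:add}
 \Bigl|\lambda_t(\omega^Y)-\lambda_t(\omega)-\sum_{x\in Y}\Delta_x\Bigr|\leq\eta a^2 .
\end{equation}
If $y\in X$ and $\dist(y,Y)\geq\rho_2$, then
\begin{equation}\label{eq:stable}
 |a_y(\omega^Y)-a_y(\omega)|\leq\eta\,(a+a_y(\omega)).
\end{equation}
\end{lemma}

\begin{proof}
Let $s^Y$ and $s^x$ be the functions $s$ for $\omega'=\omega^Y$ and $\omega'=\omega^x$. By \eqref{eq:sbound} they have norm at most $Ct^{2d}a/\gamma$, and the corresponding terms $P'DU$ have norm at most $Ct^{2d}\exp(-t^{1/5})a$. By \eqref{eq:s}, only these terms contribute to $(H^Y-M)s^Y$ on $B(y,\rho_2/2)$, and to $(H^Y-M)(s^Y-s^x)$ on $B(x,\rho_2/2)$. Hence \eqref{eq:decay} with $L=\ell$ and $k=\lfloor\rho_2/(5\ell)\rfloor$ gives
\[
 \norm{s^Y}_{B_y}\leq\eta^2a,\qquad\norm{s^Y-s^x}_{B_x}\leq\eta^2a .
\]
The claims now follow from \eqref{eq:moduli} and \eqref{eq:trace}.
\end{proof}

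Fix a Schwartz function $\Psi$ whose Fourier transform $\int\e^{-i\xi\lambda}\Psi(\lambda)\,\mathrm d\lambda$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\Psi_t(\lambda)=\e^t\Psi(\e^t\lambda)$.

\begin{proposition}\label{prop:smooth}
Let $\cB_t\subset\cA_t$ depend only on the $\omega_j$ with $|j|\leq5r_t$, and let $\nu_t$ be the image under $\lambda_t$ of the restriction of $\PP$ to $\cB_t\cap\cG_t$. Then $\norm{(\Psi_{t+1}-\Psi_t)*\nu_t}_{L^1}$ is negligible.
\end{proposition}

\begin{proof}
We work on $\cB_t$. Since $\norm{\Psi_t}_{L^1}$ is constant, events of negligible probability may be ignored.

We introduce independent auxiliary randomness. Mark each site of $X$ independently with probability $\rho_2^{-d}$, and let $F$ be the set of marked sites with no other mark within distance $\rho_2$. Let $\vartheta$ be uniform in $[\vartheta_0,2\vartheta_0]$, where $\vartheta_0=\e^{-t/2+3\sigma}$. Let $\omega^{(0)},\omega^{(1)}$ be independent copies of $\omega$.

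A \emph{mixture} is a configuration obtained from $\omega$ by using, on each block of $F$, one of $\omega,\omega^{(0)},\omega^{(1)}$. The goodness of a site involves at most one of these blocks. Thus all mixtures belong to $\cG_t$, up to negligible probability.

\emph{Step 1: A resampling that almost preserves $\PP$.}
For $x\in F$, let $\alpha_x(\omega)$ be the value of $a_x$ after the block of $x$ has been replaced by that of $\omega^{(0)}$. If this configuration is not in $\cG_t$, put $\alpha_x(\omega)=\infty$. Let
\[
 Y=Y(\omega)=\{x\in F:\alpha_x(\omega)\leq\vartheta\},
\]
and let $\omega^Y$ use $\omega^{(1)}$ on the blocks of $Y$. By \eqref{eq:oneblock}, $a_x(\omega)\leq C\alpha_x(\omega)/\gamma$ for all $x\in F$.

Fix $y\in F$, and let $\hat\omega$ be $\omega$ with the block of $y$ taken from $\omega^{(0)}$. By \eqref{eq:stable}, we have $a_x(\hat\omega)\leq C(\vartheta+\alpha_y(\omega))/\gamma$ for $x\in Y\setminus\{y\}$. Applying \eqref{eq:stable} again, now to $\hat\omega$ and $Y\setminus\{y\}$, we get
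\[
 |\alpha_y(\omega^Y)-\alpha_y(\omega)|\leq\sqrt\eta\,(\vartheta+\alpha_y(\omega)).
\]
So $Y(\omega^Y)=Y(\omega)$ unless some $\alpha_y(\omega)$ is within $C\sqrt\eta\,\vartheta_0$ of $\vartheta$. This has negligible probability, because $\vartheta$ is independent of the $\alpha_y(\omega)$.

For a fixed set $Y_0\subset F$, exchanging $\omega$ and $\omega^{(1)}$ on the blocks of $Y_0$ preserves the measure, the event $\cB_t$, and the event $\{Y(\omega)=Y(\omega^{Y_0})=Y_0\}$. Summing over $Y_0$, we see that on $\cB_t$ the laws of $\omega$ and $\omega^Y$ differ negligibly in total variation.

We may therefore replace $\lambda_t(\omega)$ by $\lambda_t(\omega^Y)$. We may then replace $\lambda_t(\omega^Y)$ by $\lambda_t(\omega)+S$, where $S=\sum_{x\in Y}\Delta_x$. Indeed, the error in \eqref{eq:add} is at most $\eta\e^{-t+7\sigma}$, while $\norm{\Psi_t'}_{L^1}=C\e^t$.

\emph{Step 2: Fourier analysis.}
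Up to negligible probability, the following statements hold. First, $\omega\in\cG_t^+$. Second, by Markov's inequality, $\PP_x(\omega^x\notin\cG_t^+)\leq1/t$ for all $x\in X$. Third, $F$ contains at least $t^{1/6}$ critical sites, since the sites of Lemma~\ref{lem:many} belong to $F$ independently, each with probability at least $c\rho_2^{-d}$. By \eqref{eq:oneblock}, these critical sites lie in $Y$.

Condition on $\omega,\omega^{(0)},F$ and $\vartheta$. Then the $\Delta_x$, $x\in Y$, are independent, and Lemma~\ref{lem:phase} gives
\[
 |\EE\e^{i\xi S}|\leq\exp(-t^{1/10})\qquad\text{for }\e^t\leq|\xi|\leq6\e^t .
\]
This range contains the Fourier support of $\Psi_{t+1}-\Psi_t$. The function $\EE(\Psi_{t+1}-\Psi_t)(\cdot-S)$ is thus bounded by $C\e^t\exp(-t^{1/10})$, and its $L^1$-norm on $[-\e^{-t+9\sigma},\e^{-t+9\sigma}]$ is negligible. Its $L^1$-norm outside this interval is negligible as well, because $|S|\leq\e^{-t+8\sigma}$ by \eqref{eq:oneblock} and $\Psi$ decays rapidly.
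\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $Q$ and a large $t_0$, and apply Proposition~\ref{prop:smooth} to $\cB_t=\cA_{t_0}\cap\dots\cap\cA_t$. By Lemma~\ref{lem:cluster},
\[
 \norm{\Psi_{t+1}*(\nu_{t+1}-\nu_t)}_{L^1}\leq C\,\PP(\cB_t\setminus\cB_{t+1})+O(t^{-2}).
\]
The events $\cB_t\setminus\cB_{t+1}$ are disjoint. Hence $(\Psi_t*\nu_t)_t$ is a Cauchy sequence in $L^1(\RR)$.

Almost surely on $\cB_\infty=\bigcap_t\cB_t$, the event $\cG_t$ holds for all large $t$, and $\lambda_t$ converges to a limit $\lambda_\infty$. So $\Psi_t*\nu_t$ converges in the sense of distributions to the law of $\lambda_\infty$ on $\cB_\infty$. This law is therefore absolutely continuous.

Now let $Q$ run through a countable norm dense set of finite rank projections, and let $t_0$ run through the large integers. By Proposition~\ref{prop:loc} and Lemma~\ref{lem:cluster}, almost surely every eigenvalue in $I$ equals one of the countably many variables $\lambda_\infty$ obtained in this way. A null set $Z\subset I$ thus almost surely contains no eigenvalue. Since the spectrum in $I$ is pure point, $\indic_Z(H_\omega)=0$ almost surely, and $\nu(Z)=0$.
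\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:msa}}\label{sec:appendix}

We use the following eigenvalue lifting estimate from \cite[Section~2.1]{NTTV18}. Consider a cube with periodic boundary conditions, tiled by cubes of side $G$. Let $V_1,V_2$ be bounded, with $V_2\geq0$ and $V_2\geq\alpha$ on a ball of radius $\delta$ in each tile. If the $i$-th eigenvalue of $-\Delta+V_1+V_2$ is at most $b$, where $b>0$, then it exceeds the $i$-th eigenvalue of $-\Delta+V_1$ by at least
\begin{equation}\label{eq:lifting}
 \alpha(\delta/G)^{N(1+G^{4/3}\norm{V_1+V_2}_\infty^{2/3}+G\sqrt b)},\qquad N=N(d).
\end{equation}

\begin{lemma}[cf.~\cite{ST20}]\label{lem:initial}
Let $p>0$ and let $L$ be large. Then $0$ is $L$-gapped with probability at least $1-L^{-p}$. An $L$-gapped site is $(E,L)$-good whenever $|E-E_*|\leq L^{-1/4}$.
\end{lemma}

\begin{proof}
Let $G=\lceil(\log L)^{3/5}\rceil$, and let $n\in[7L,8L]$ be an odd multiple of $G$. With probability at least $1-CL^dq^{cG^d}\geq1-L^{-p}$, each tile contains balls $B(j,\delta_-)$ and $B(j',\delta_-)$ with $j,j'\neq0$, $\omega_j\geq1/4$ and $\omega_{j'}\leq3/4$.

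The $i$-th eigenvalue of $H^{n,0}_\omega$ lies between those for the constant configurations $0$ and $1$. The interval between the latter is contained in $\Sigma$, so it lies on one side of the gap adjacent to $E_*$. At bounded energies, \eqref{eq:lifting} keeps the eigenvalue at distance at least $\exp(-(\log L)^{9/10})$ from both ends of this interval, whatever the value of $\omega_0$. This proves the first claim.

For the second claim, cut $u$ off in $A(x;L/2,L)$ and apply the resolvent of $H^{n,x}_\omega$. By the Combes--Thomas estimate, see \cite{Sto01}, its norm between unit cubes at distance $r$ is at most $CL^{1/4}\exp(-cL^{-1/4}r)$.
\end{proof}

The next lemma uses Meshkov's weight \cite{Mes92}.

\begin{lemma}\label{lem:meshkov}
Let $|E-E_*|\leq1$ and $1\leq p\leq r$. If $H_\omega u=Eu$ on $B(r+1)$, then
\[
 \norm u_{A(r-p,r)}\leq\exp(Cr^{1/3}p)\norm u_{A(r,r+1)}.
\]
Moreover, $(H_\omega-E)v=f$ has a solution on $B(r)$ with $\norm v\leq\exp(Cr^{4/3})\norm f$.
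\end{lemma}

\begin{proof}
Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\varphi=\tau\langle x\rangle^{4/3}$. The commutator of the symmetric and antisymmetric parts of $\e^\varphi\Delta\e^{-\varphi}$ gives, for compactly supported $v$,
\begin{align*}
 \norm{\e^\varphi\Delta\e^{-\varphi}v}^2&\geq\int4\varphi''(\nabla v,\nabla v)+4\varphi''(\nabla\varphi,\nabla\varphi)v^2-(\Delta^2\varphi)v^2\\
 &\geq\int c\tau\langle x\rangle^{-2/3}|\nabla v|^2+c\tau^3|x|^2\langle x\rangle^{-2}v^2-C\tau v^2 .
\end{align*}
Integration by parts with the vector field $x\langle x\rangle^{-4/3}$ shows
\[
 c\int\langle x\rangle^{-4/3}v^2\leq\int\tau^{-1}\langle x\rangle^{-2/3}|\nabla v|^2+\tau|x|^2\langle x\rangle^{-2}v^2 .
\]
Hence $\norm{\e^\varphi\Delta\e^{-\varphi}v}\geq c\tau\norm v$ for large $\tau$. Fixing $\tau$ large, we get $\norm{\e^\varphi\phi}\leq\norm{\e^\varphi(H_\omega-E)\phi}$ for compactly supported $\phi$. The first claim follows by a cutoff in $A(r,r+1)$, and the second by duality.
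\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:msa}]
Let $\eps=1/(100d^2)$, $\zeta=\eps/2$ and $p=(d+1)/\eps$. Denote by $\pi(L)$ the probability that $0$ is not $(E,L)$-good. Let $\ell_0$ be so large that Lemma~\ref{lem:calm} holds, that Lemma~\ref{lem:initial} applies for $L\geq\sqrt{\ell_0}$, and that
\begin{equation}\label{eq:calmsum}
 \ell_0^{-p}+\sum_{|z|\geq\ell_0}|z|^{-p/2}\leq1/2 .
\end{equation}
Let $L_1$ be large and $I=\{|E-E_*|<L_1^{-1/4}/2\}$. For $E\in I$ we then have $\pi(L)\leq L^{-p}$ on $[\sqrt{\ell_0},L_1]$. We show that for $L\geq L_1$ this bound on $[\sqrt{\ell_0},\sqrt L]$ implies $\pi(L)\leq\e^{-L^\zeta}$. The theorem follows by induction and \eqref{eq:calmsum}.

In this proof we put
\[
 \ell=L^\eps,\qquad\rho=\ell^6,\qquad w=L^{2/5},\qquad\eta=\e^{-w/(2\ell)}.
\]
By the hypothesis and \eqref{eq:calmsum}, a site is $(E,\rho)$-calm with probability at least $1/2$. Let $\Gamma_j=A(jw,(j+1)w)$, $[u]_j=\norm u_{\Gamma_j}$ and $[u]_{-1}=0$. A cube $\Lambda(x)$ is \emph{bad} if $x$ is not $(E,\ell)$-good, and a shell $\Gamma_j$ is \emph{clean} if it meets no bad cube. If $\Gamma_{j-1},\Gamma_j,\Gamma_{j+1}$ are clean, then by \eqref{eq:decay} all solutions of $H_\omega u=Eu$ satisfy
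\begin{equation}\label{eq:convex}
 [u]_j\leq\eta([u]_{j-1}+[u]_{j+1}).
\end{equation}

\emph{Step 1: Counting decaying solutions.}
Let $n_j$ be the largest dimension of a space of $L^2$-solutions on $B((j+1)w)$ on which $[u]_j\leq[u]_{j-1}$. Thus $n_0=0$. If $\Gamma_j$ meets $k$ bad cubes, then
\begin{equation}\label{eq:count}
 n_{j+1}\leq n_j+C\ell^{d^2}k .
\end{equation}
Indeed, take a space realizing $n_{j+1}$. Divide these bad cubes into subcubes of side about $c\ell^{-d}$, and require $u$ to have mean zero on each. By the inequalities of Poincar\'e and Caccioppoli, $u$ then satisfies the estimate defining goodness at the bad cubes too. Hence $[u]_j\leq\frac14([u]_{j-1}+[u]_j+[u]_{j+1})$, and so $[u]_j\leq[u]_{j-1}$. Restriction to $B((j+1)w)$ is injective on this space, because $[u]_{j+1}\leq[u]_j$. This proves \eqref{eq:count}.

For $1\leq j\leq L/w-6$, let $\cX_j$ be the event that $n_{j+4}\geq n_j\geq1$ and that $\Gamma_{j-1},\dots,\Gamma_{j+4}$ are clean. Put $r=(j+2)w$. In the next two steps we show
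\begin{equation}\label{eq:stage}
 \PP\bigl(\cX_j\bigm|\omega_i,\ |i|\leq r+\delta_+\bigr)\leq\tfrac12(1+q).
\end{equation}
Fix these variables. They determine the potential on $B(r)$, and hence $n_j$. For $\omega\in\cX_j$ choose an $n_j$-dimensional space $\cU(\omega)$ of solutions on $B((j+5)w)$ with $[u]_{j+4}\leq[u]_{j+3}$. By \eqref{eq:convex}, its elements satisfy $[u]_i\leq2\eta[u]_{i-1}$ for $j\leq i\leq j+3$. The maximality of $n_j$ therefore has the following consequence. For every solution $v_0$ on $B((j+1)w)$ there is $v\in\cU(\omega)$ with
\begin{equation}\label{eq:match}
 [v-v_0]_{j-1}\leq[v-v_0]_j .
\end{equation}

\emph{Step 2: Choice of a site.}
Let $T(u,r')=\norm u_{A(r',(j+5)w)}$. For $u\in\cU(\omega)$ and $r-\rho\leq r'\leq r$, estimate \eqref{eq:decay} on $A(r'+2\ell,(j+4)w)$ gives $T(u,r'+2\ell)\leq T(u,r')/2$. Fix one $\omega^\circ\in\cX_j$ and $v^\circ\in\cU(\omega^\circ)$ with $T(v^\circ,r-\rho)=1$. There is a site $z$ such that $v^\circ$ has norm at least $2L^{-d}$ on $\Lambda(z)\cap A(r-\rho,r)$. Choose a site $y$ with $|y-z|\leq5\rho$ and $|y|\geq r+3\rho$.

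Given $\omega\in\cX_j$, choose $v\in\cU(\omega)$ by \eqref{eq:match} with $v_0=v^\circ$. The difference $v-v^\circ$ is a solution on $B(r)$. By \eqref{eq:decay} and \eqref{eq:match}, its norm on $A(jw,r-\rho/2)$ is at most $T(v-v^\circ,r-\rho/2)$. Consequently,
\[
 T(v-v^\circ,r-\rho)\leq2^{2-\rho/(4\ell)}\bigl(T(v,r-\rho)+1\bigr),
\]
so the left-hand side is at most $\e^{-\ell}$. It follows that $\norm v_{\Lambda(z)}\geq L^{-d}$ and $T(v,r-\rho)\leq2$. Lemma~\ref{lem:meshkov} gives $\norm v_{B(y,12\rho)}\leq\exp(CL^{1/3}\rho)$. By Lemma~\ref{lem:three}(a) with the radii $\delta_-,6\rho,12\rho$,
\[
 a:=\norm{W_y^{1/2}v}\geq\exp(-L^{0.36})\geq\eta^{1/4}.
\]

\emph{Step 3: If $y$ is calm, then $\omega_y$ is almost determined.}
Let $\omega,\omega'\in\cX_j$ differ only at $y$, by an amount $b$, and let $y$ be $(E,\rho)$-calm. With $v$ as in Step~2, choose $v'\in\cU(\omega')$ by \eqref{eq:match} with $v_0=v$. Put $s=v'-v$ and $\Omega=A(jw,(j+4)w)$. Since $(H_{\omega'}-E)s=-bW_yv$, estimates \eqref{eq:decay} and \eqref{eq:match} give
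\[
 \norm s_\Omega\leq C\e^{2\ell^2}a+[s]_{j+4}.
\]
Moreover, $[v]_{j+4}\leq4\eta$ and $[v']_{j+4}\leq2\eta(2+\norm s_\Omega)$. Hence $\norm s_\Omega\leq C\e^{2\ell^2}a$, and Lemma~\ref{lem:calm} applies with $f=0$. Together with Green's formula, using a cutoff in $\Gamma_{j+4}$, it gives
\[
 c|b|a^2\leq|b|\langle v,W_yv'\rangle\leq C[v]_{j+4}[v']_{j+4}\leq\eta .
\]
Thus $|b|<1/4$. The calmness of $y$ is independent of $\omega_y$ and of the fixed variables, so \eqref{eq:stage} follows from \eqref{eq:q}.

\emph{Step 4: Conclusion.}
The probability that $B(2L)$ contains $\lceil\ell\rceil$ bad cubes with mutual distances above $3\ell$ is at most $(CL^d\ell^{-p})^{\ell}\leq\e^{-\ell}$. The event $\cX_{j-4}$ depends only on the variables fixed in \eqref{eq:stage}. So the probability that $\lceil\ell\rceil$ consecutive events $\cX_j,\cX_{j+4},\dots$ occur is at most $L\e^{-c\ell}$. With probability at least $1-\e^{-L^\zeta}$ neither happens, and we assume this from now on.

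There are then at most $C\ell^{d+1}$ bad cubes in $B(2L)$. By \eqref{eq:count}, there are at most $C\ell^{d^2+d+1}$ indices $j\leq L/w-6$ for which $\Gamma_j$ is not clean or $n_{j+1}\neq n_j$. A stretch between two such indices on which $n_j\geq1$ has length at most $C\ell$. Hence all but $L^{1/10}$ indices $j\leq L/w-6$ have $n_j=0$ and clean shells $\Gamma_{j-1},\Gamma_j,\Gamma_{j+1}$.

Let $u$ be a solution on $B(L)$. For these indices $[u]_{j-1}\leq[u]_j$, and so $[u]_j\leq2\eta[u]_{j+1}$ by \eqref{eq:convex}. For the remaining ones, $[u]_j\leq\exp(CL^{1/3}w)[u]_{j+1}$ by Lemma~\ref{lem:meshkov}. Therefore
\[
 [u]_0\leq\exp\bigl(-cL/\ell+CL^{5/6}\bigr)\norm u_{B(L)}\leq L^{-d}\norm u_{B(L)}.
\]
For general $u$, we first subtract the solution of $(H_\omega-E)v=(H_\omega-E)u$ provided by Lemma~\ref{lem:meshkov}. This shows that $0$ is $(E,L)$-good.
\end{proof}

\end{document}
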